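\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\FF{{\mathbb F}}
\def\GG{{\mathbb G}}
\def\KK{{\mathbb K}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\HHH{{\mathcal H}}
\def\OOO{{\mathcal O}}
\def\PPP{{\mathcal P}}
\def\SSS{{\mathcal S}}
\def\fD{{\mathfrak D}}
\def\fN{{\mathfrak N}}
\def\res{{\rm res}}
\def\bangle#1{{\langle #1 \rangle}}

\title[Irrationality of smooth hypersurfaces]{Irrationality of smooth hypersurfaces in positive characteristic}
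\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that over an algebraically closed field of positive characteristic no smooth hypersurface of degree at least four is ruled, whatever its dimension. In particular, such a hypersurface is never rational.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the rationality problem for smooth hypersurfaces $X \subseteq \PP^{n+1}$ of degree $d$. Quadrics and certain cubics are rational, and it is an old question whether this can happen for $d \ge 4$; see~\cite{Ko3} for a survey. For $d = n+1$, the method of Iskovskikh and Manin~\cite{IM}, in the form given by de Fernex~\cite{dF}, excludes all smooth complex hypersurfaces. For smaller degrees, most results concern very general hypersurfaces. Koll\'ar~\cite{Ko1} proved that the very general complex one is not ruled once $d$ exceeds roughly $2n/3$; see Fiammengo~\cite{Fi} for a refinement. After work of Colliot-Th\'el\`ene, Pirutka, Totaro and Schreieder~\cite{CP,To2,Sch}, stable irrationality of very general hypersurfaces of all dimensions was recently obtained by Hotchkiss~\cite{Ho} for $d \ge 5$ and by B\"ohning, von Bothmer, Pirutka and Zhang~\cite{BBPZ} for $d=4$, over uncountable fields of characteristic not two.

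Our ground field $\KK$ is algebraically closed of characteristic $p>0$. The results just mentioned do not decide the question for a given equation over $\KK$, and over $\overline{\FF}_p$ no hypersurface is very general. Moreover, weak factorization, on which the obstructions from quantum cohomology~\cite{KKPY} rest, is not available. Recall that a variety is \emph{ruled} if it is birational to a product $Z \times \PP^1$. Our main result answers the question for all smooth hypersurfaces and all $p$.

\begin{theorem}\label{thm:main}
Let $X \subseteq \PP^{n+1}_\KK$ be a smooth hypersurface of degree $d \ge 4$ and dimension $n \ge 1$. Then $X$ is not ruled. In particular, $X$ is not rational.
\end{theorem}

Cubic surfaces show that the bound on $d$ is sharp. The proof, completed in Section~\ref{sec:proof}, uses no resolution of singularities and applies without change in characteristic zero. It makes no statement on stable rationality. As consequences, we treat the unirational Fermat hypersurfaces in Corollary~\ref{cor:fermat} and obtain a criterion for singular complex hypersurfaces in Corollary~\ref{cor:reduction}.

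Let us outline the argument. A ruling singles out one rational curve through a general point of $X$. This curve is characterized by conditions on its jets at finitely many points. We attach to all such conditions a count with values in a ring of Laurent series, using \'etale cobordism and a formal group law of large height over $\FF_2$ or $\FF_3$. A ruling produces a count with a pole. On the other hand, an induction over the cyclic covers $s \mapsto s^\ell$ of the affine line shows that for $d \ge 4$ no count has a pole.

Several ingredients have well known models. The counts are built like Givental's localization series for quasimaps~\cite{Gi}, and the jet spaces are finite dimensional relatives of the loop spaces of Kapranov and Vasserot~\cite{KV}. Hu, Li and Ruan~\cite{HLR} translate birational modifications into local conditions on curves. Abouzaid, McLean and Smith~\cite{AMS} count curves in Morava $K$-theories. We also use the stratification argument of Atiyah and Bott~\cite{AB} and a slope factorization of series as in Reineke's work~\cite{Re}.

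\tableofcontents

\section{Background on \'etale cobordism}\label{sec:background}

Here we fix the cohomology theory and provide what we need on symmetric powers. Theorem~\ref{thm:main} is clear for curves, so let $n \ge 2$. We write $f$ for the equation of $X$ and $V \subseteq \AA^{n+2}$ for the affine cone, and we set $T := \GG_m$.

Fix $\ell \in \{2,3\}$ different from $p$. Let $E$ be the $\ell$-completed complex cobordism spectrum. It is an $E_\infty$-ring, and $E^*$ is a polynomial ring over $\ZZ_\ell$. All other spectra are tacitly $\ell$-completed, bounded below and of finite type. By the \emph{degree} of a class we mean half of its cohomological degree.

\'Etale realization assigns to a smooth quasiprojective variety $W$ with a closed subset $Y$ a finite spectrum $M_Y(W)$, whose cohomology modulo $\ell$ is $H^*_Y(W,\FF_\ell)$. It respects products and satisfies \'etale descent~\cite{Qu1,Ba}. The $E$-cohomology groups $E^*_Y(W)$ of these spectra form an oriented cohomology theory with the formal group law of complex cobordism~\cite[Sec.~3]{Qu2}. So we have localization sequences, Thom isomorphisms, Euler classes and projective push-forwards with supports, and the projection, base change and excess intersection formulae hold~\cite{De,Le}.

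For smooth quotient stacks, one passes to the limit over the usual approximations~\cite{To1}. The groups are then profinite in each degree, and \emph{span} always means closed linear span. Affine bundles, gerbes under connected unipotent groups and finite universal homeomorphisms $\pi$ induce isomorphisms by pull-back. In the last case $\pi_*$ is an isomorphism too, because $\pi_*1$ has rank a power of $p$ and hence is a unit. We have $E^*(BT) = E^*[[u]]$, and the character of weight $j$ has Euler class $u_j := [j](u)$.

\begin{remark}\label{rem:fund}
Let $Z$ be an integral closed substack of a smooth quotient stack. Then there is a class supported on $Z$ which, along the smooth locus of $Z$, is the Thom class times a class of degree zero and rank one. Indeed, on each approximation, Gabber's theorem~\cite{IT} provides a smooth projective alteration of $Z$ of degree prime to $\ell$. As in~\cite{Qu2}, we push $1$ forward and divide by this degree. By compactness, a class with the required property exists in the limit.
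\end{remark}

\begin{lemma}\label{lem:euler}
Let $\SSS$ be a smooth quotient stack. The Euler class of a vector bundle on $\SSS \times BT$ having only nonzero $T$-weights is a nonzerodivisor on $E^*(\SSS)[[u]]$. The same holds for a space $\SSS$ of finite type, also if we replace $E^*(\SSS)$ with the cohomology of a Thom spectrum over $\SSS$ smashed with a further spectrum.
\end{lemma}

\begin{proof}
It suffices to treat a finite approximation. Its cohomology $M$ is finitely presented over the coherent ring $E^*$, and the Euler class is a product of elements $u_j$ with $j \ne 0$ plus a nilpotent element. So we have to see that $u_j$ acts injectively on $M[[u]]$. The module $M$ is induced from a polynomial subring in finitely many variables. Thus it has a finite filtration by domains $E^*/\mathfrak{p}$ with $\mathfrak p$ generated in that subring. For every $h$, the coefficient of $u^{\ell^h}$ in $u_\ell$ is a polynomial generator of $E^*$. Hence $u_\ell$, and with it each $u_j$, is nonzero modulo $\mathfrak p$.
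\end{proof}

For a subgroup $H \subseteq \Sigma_k$ and a spectrum $A$, write $\DD_H A := (A^{\wedge k})_{hH}$ and $\DD_k := \DD_{\Sigma_k}$. The module $E \wedge \DD_H A$ is a functor of the module $E \wedge A$. We call a module map $E \wedge A \to E \wedge A'$ \emph{universally onto} if $E^*(U \wedge A') \to E^*(U \wedge A)$ is onto for every spectrum $U$. The next lemma is a variant of the known results on wreath products, compare~\cite{HKR}.

\begin{lemma}\label{lem:powers}
Let $A$ be a wedge of spheres of dimension at least $a \ge 0$. Then there is a universally onto map $E \wedge \DD_k A \to E \wedge A'$, where $A'$ is a wedge of spheres of dimension at least $ka$.
\end{lemma}

\begin{proof}
By transfer, we may replace $\Sigma_k$ with an $\ell$-Sylow subgroup, which is a product of iterated wreath products of $\mu_\ell$. Universally onto maps are stable under composition and smash products. So it is enough to treat $\DD_H(\DD_{\mu_\ell}A)$, assuming the assertion for $H$.

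The spectrum $\DD_{\mu_\ell}A$ is a wedge of spheres and of Thom spectra over $B\mu_\ell$ of multiples of the regular representation. By the Thom isomorphism, $E \wedge \DD_{\mu_\ell}A \simeq E \wedge Q$, where $Q$ has no cells below dimension $\ell a$ and is a wedge of spheres, of suspensions of $B\mu_{\ell+}$ and, if $\ell=2$, of suspensions of the pointed space $B\mu_2$. Replacing $\mu_\ell$ with $S^1$ gives a map $Q \to Q'$, where $E \wedge Q'$ is free on cells of dimension at least $\ell a$. It remains to show that $\DD_HQ \to \DD_HQ'$ is universally onto.

This map is a retract of a wedge of maps of Thom spectra
$$
B(\mu_\ell^j \rtimes H')^{\mathcal V} \ \to \ B((S^1)^j \rtimes H')^{\mathcal V},
$$
where $H' \subseteq H$ and $\mathcal V$ is a real representation of $H'$. Let $(S^1)^j \rtimes H'$ act on $\CC^j$ by $\ell$-th powers and permutations. Then our map is induced by the inclusion $(\CC^*)^j \subseteq \CC^j$. Stratify the complement by the vanishing coordinates. The stabilizer $G$ of a point in a stratum contains a central circle acting trivially on $\mathcal V$ and with weight $\ell$ on the normal space. Pull-back along the multiplication $G \times S^1 \to G$ is split injective. Thus the normal Euler class is a nonzerodivisor by Lemma~\ref{lem:euler}. Consequently all Gysin maps are injective, and restriction to $(\CC^*)^j$ is onto.
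\end{proof}

By a \emph{label stack} we mean a finite product of stacks $W^{(k)} := [W^k/\Sigma_k]$, where each $W$ is a point, $B\GG_m$ or $X$. We map $X$ to $B\GG_m$ by $\OOO(1)$.

\begin{lemma}\label{lem:labels}
\begin{enumerate}
\item The cohomology of a label stack is spanned by external products of classes of nonnegative degree on its factors.
\item The group $E^*(X^{(k)})$ is spanned by transfers of classes $a_0 \times a_1 \times a_2$ on $X^{(k_0)} \times X^{(k_1)} \times X^{(k_2)}$, where $k_0+k_1+k_2=k$. Here $a_0$ comes from $B\Sigma_{k_0}$, the class $a_1$ comes from $(B\GG_m)^{(k_1)}$, and
$$
\deg a_1 \ge k_1, \qquad \deg a_2 \ge k_2n/2.
$$
The same holds for $B\GG_m$ in place of $X$, with $k_2 = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $\ell$-adic cohomology of each $W$ is torsion free, so $E \wedge M(W)$ is a free module. As $M(W^{(k)}) = \DD_kM(W)$ holds, Lemma~\ref{lem:powers} gives~(i).

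By the weak Lefschetz theorem, $E^*(X)$ is generated by $1$, the positive powers of the hyperplane class and classes of degree at least $n/2$. These define a split injection $E \wedge M(X) \to E \wedge (A_0 \vee A_1 \vee A_2)$, where $A_0 = S^0$ and $A_1$, $A_2$ are wedges of spheres of dimension at least $2$ and $n$. Applying $\DD_k$ gives a split injection into the sum of the $E \wedge \DD_{k_0}A_0 \wedge \DD_{k_1}A_1 \wedge \DD_{k_2}A_2$. Its components are the transfers followed by the extended powers of the three maps~\cite[Ch.~II]{BMMS}. Now~(ii) follows from Lemma~\ref{lem:powers}. For $B\GG_m$, omit $A_2$.
\end{proof}

\begin{construction}\label{constr:rings}
Let $N>1$ be a power of $\ell$. The Honda formal group law over $\FF_\ell[v]$, where $\deg v = 1-N$, satisfies $u_\ell = vu^N$; see~\cite[App.~A2]{Ra}. Set $z := vu^{N-1}$ and consider the graded rings
$$
R := \FF_\ell[v][[u]] \ \subseteq \ R_1 := \FF_\ell[[z]][u^{\pm1}] \ \subseteq \ K := \FF_\ell((z))[u^{\pm 1}].
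$$
The formal group law gives a homomorphism $E^*[[u]] \to R$. Note that $u^{-1} \notin R$. An element of $R_1$ of degree $j \ge 0$ lies in $u^jR$, and an element of $zR_1$ of degree at least $2-N$ lies in $uR$. If $\ell \nmid j$, then $u_j/u$ is a unit of $\FF_\ell[[z]]$. The substitution $u \mapsto uz$, $z \mapsto z^N$ defines an endomorphism $\varphi$ of $K$ with $\varphi(v) = v$ and $\varphi(u_j) = u_{\ell j}$. Finally, set
$$
\Gamma(m) := \prod_{0<j\le m} u_j \quad \text{for } m \ge 0,
\qquad
\Gamma(m) := \prod_{m<j<0} u_j^{-1} \quad \text{for } m<0.
$$
\end{construction}

\section{Jets along divisors}\label{sec:jets}

In this section we introduce the groups of local conditions on curves and the counts attached to them. Then we determine generators for these groups.

\begin{construction}\label{constr:jets}
A \emph{system} is a finite set $C$ of \emph{colors}, each declared \emph{free} or \emph{pinned} and equipped with an integer $g_c$. We think of $\beta \in \NN^C$ as prescribing $\beta_c$ points of color $c$, and write $|\beta|$ for the number of free points.

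Let $\fD_\beta$ be the stack of formal curves $S$, \'etale over the affine line with coordinate $s$, together with effective divisors $D_c$, finite and flat of degree $\beta_c$. We require that $S$ is complete along $\sum D_c$ and that $s$ vanishes on the sum of the pinned divisors. Over a geometric point, $S$ is a disjoint union of formal discs, several of which may lie over the same point of $\AA^1$. If $\beta$ has at most one pinned point, set
$$
A_\beta := \prod_{c \text{ free}} {\rm Sym}^{\beta_c} \AA^1 .
$$
For each decomposition $\beta = \sum \beta_i$ into such vectors, disjoint union gives an \'etale chart $\prod A_{\beta_i} \to \fD_\beta$. These charts cover $\fD_\beta$.

Let $\fN_\beta \to \fD_\beta$ parametrize in addition a line bundle $L$ on the thickening $\sum \rho_cD_c$, where $\rho_c \gg 0$, and a tuple $x \in H^0(L)^{n+2}$. Both stacks are smooth. Choosing bases of the finite algebra of the thickening and of $H^0(L)$ presents them as quotients of quasiprojective schemes. Put $G := \sum g_cD_c$. Let $Y_\beta \subseteq \fN_\beta$ be the closed subset where, on every disc, the order of $f(x)$ is at least the multiplicity of $G$. The torus $T$ acts by scaling $\AA^1$, so that the function $s$ has weight $-1$. We set
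$$
\HHH_\beta := E^*_{[Y_\beta/T]}([\fN_\beta/T]).
$$
Enlarging the $\rho_c$ changes $\fN_\beta$ by affine bundles and unipotent gerbes. So it does not affect $\HHH_\beta$, and we do it without further notice.
\end{construction}

\begin{construction}\label{constr:pairing}
A \emph{multidegree} is a pair $a = (\beta,e) \in \NN^C \times \NN$. Set
$$
\chi(a) := de - \sum g_c\beta_c .
$$
We call $a$ a \emph{block} if it is nonzero and has at most one pinned point. We call it \emph{low} if it has no pinned point and $\chi(a) \le 0$.

Consider blocks $b_i = (\beta_i,e_i)$, where $1 \le i \le r$, with sum $(\beta,e)$, and nonzero vectors $y_i \in \AA^{n+2}$. For each $i$ with $\beta_i \ne 0$, take a formal disc at $s=0$ with the divisors $\beta_{i,c} \cdot 0$ and the tuple $x = y_is^{e_i}$. Here $L$ is trivial, and linearized such that $s^{e_i}$ is invariant. This defines a morphism
$$
(\AA^{n+2} \setminus 0)^r \times BT \ \to \ [\fN_\beta/T],
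$$
whose points we call the \emph{fixed points} of $b_1,\ldots,b_r$. The preimage of $Y_\beta$ is given by $f(y_i)=0$ for all $i$ with $\chi(b_i)<0$, hence is smooth and connected. Given $\xi \in \HHH_\beta$, we pull back, invert the Thom isomorphism, restrict to a point and map to $R$. Denote the result by $\res_{b_1,\ldots,b_r}(\xi)$.

Let $\PPP$ be the polynomial ring over $\ZZ$ with one variable $F_b$ of multidegree $b$ for each block $b$. We pair its component of multidegree $(\beta,e)$ with $\HHH_\beta$ by
$$
\bangle{F_{b_1}\cdots F_{b_r},\xi} := \kappa(b_1) \cdots \kappa(b_r)\, \res_{b_1,\ldots,b_r}(\xi) \ \in \ K,
$$
where for a block $b = (\beta,e)$ we put
$$
\kappa(b) := \frac{\Gamma(\chi(b))}{\Gamma(e)^{n+2}\prod_{c \text{ free}}\Gamma(\beta_c)} .
$$
The pairing is continuous and $E^*[[u]]$-linear in $\xi$. For $P$ of multidegree $a=(\beta,e)$, we call the $\bangle{P,\xi}$ the \emph{values} of $P$. They satisfy
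\begin{equation}\label{eq:degree}
\deg \bangle{P,\xi} = \deg \xi + \chi(a) - (n+2)e - |\beta| .
\end{equation}
\end{construction}

\begin{construction}\label{constr:series}
A formal series graded by multidegrees is \emph{low} if it has constant term $1$ and only terms of low multidegree. Low series form a group. For any series $J$ with constant term $1$, induction on the multidegree yields a unique low series $J_-$ such that $J/J_-$ has no nonconstant term of low multidegree. Its coefficients are integer polynomials in those of $J$. We set
$$
F := 1 + \sum_b F_b, \qquad I := F/F_- = 1 + \sum_b I_b ,
$$
where $b$ runs through the blocks. The values of the $I_b \in \PPP$ are our counts.

Suppose that a graded homomorphism $\theta$ maps $F$ to the product of a series $J$ and a low series. Then $\theta(I) = J/J_-$ holds by uniqueness. In other words,
\begin{equation}\label{eq:refactor}
\theta(I_b) = \sum_{\gamma \text{ low}} J_{b-\gamma}\,(J_-^{-1})_\gamma .
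\end{equation}
\end{construction}

Next we stratify $\fN_\beta$. A disc of a geometric point has a vector $m \in \NN^C$ of multiplicities; set $g(m) := \sum g_cm_c$. Let $j$ be the minimum of the order of $x$ and $\max(0,\lceil g(m)/d \rceil)$. We call $\lambda = (m,j)$ the \emph{type} of the disc. Put $W_\lambda := X$ if $dj<g(m)$ and $W_\lambda := B\GG_m$ otherwise. A \emph{stratum} is given by fixing the number $k_\lambda$ of discs of each type, and its label stack is $\prod W_\lambda^{(k_\lambda)}$. We order the strata by decreasing number of discs, then by their multiplicities in any way, and then by increasing sum of the $j$. Initial segments are then open.

\begin{lemma}\label{lem:strata}
The filtration of $\HHH_\beta$ by supports has one graded piece $E^*(\SSS)[[u]]$ for each stratum, where $\SSS$ is its label stack. In particular, all classes on the open stratum extend. The same holds for $\fD_\beta$, with points as labels, for products of these stacks, and if $T$ acts via $t \mapsto t^\ell$.
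\end{lemma}

\begin{proof}
Fix the multiplicities first. On a chart, the locus where a disc does not split is the image of $a \mapsto ((s-a)^{m_c})_c$, where $a=0$ for a pinned disc. This map is a power of Frobenius followed by a closed embedding. So we obtain a smooth substack of $\fD_\beta$, and its normal weights are positive. After base change along a finite universal homeomorphism, we may use the centers $a$ of the discs as coordinates.

Now fix the numbers $j$ as well. This gives a smooth substack, on which we write $x = (s-a)^jx'$ for each disc. If $dj \ge g(m)$, then $Y_\beta$ imposes no condition. Otherwise $x'(a) \ne 0$, and $Y_\beta$ is given by the first $g(m)-dj$ coefficients of $f(x')$. As $X$ is smooth, these equations are transversal and define an iterated affine bundle over $V \setminus 0$. Thus the part of $Y_\beta$ in the stratum is smooth. Its quotient by $T$ has the cohomology of $\SSS \times BT$, which maps to it by taking $a=0$ and $x'$ constant and $T$-invariant.

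The normal directions for fixing $j$ have the weights $1,\ldots,j$. So their Euler class is a nonzerodivisor by Lemma~\ref{lem:euler}. By the self-intersection formula the Gysin maps are injective, and we obtain the filtration for fixed multiplicities. The normal Euler class from the first paragraph is a nonzerodivisor on each of its graded pieces, hence on the whole group. So the remaining Gysin maps are injective too. The variants are proven in the same way.
\end{proof}

\begin{lemma}\label{lem:product}
If homogeneous elements $P_1,P_2 \in \PPP$ have values in $u^{i}R$ and $u^{j}R$, then $P_1P_2$ has values in $u^{i+j}R$.
\end{lemma}

\begin{proof}
The pairing with $P_1P_2$ factors through pull-back along the disjoint union map $\fN_{\beta_1} \times \fN_{\beta_2} \to \fN_{\beta_1+\beta_2}$. On a class $\xi_1 \times \xi_2$ it gives $\bangle{P_1,\xi_1}\bangle{P_2,\xi_2}$. By Lemmas~\ref{lem:strata} and~\ref{lem:labels}~(i), such classes span the equivariant cohomology supported on $Y_{\beta_1} \times Y_{\beta_2}$.
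\end{proof}

\begin{definition}\label{def:basic}
Consider a system with $g_c \le 1$ for all $c$, and $\xi \in \HHH_\beta$.
\begin{enumerate}
\item We call $\xi$ \emph{split} if it is the pull-back of an external product on $\fN_{\beta-\alpha} \times \fD_\alpha$, where $\alpha \ne 0$ consists of free points with $g_c=0$.
\item We call $\xi$ \emph{deep} if $\deg \xi \ge k(1+n/2) + k_1$, where $k$ is the number of all points with $g_c=1$ and $k_1$ the number of free points with $g_c=0$.
\end{enumerate}
\end{definition}

In~(i), we always assume that $\alpha$ and $\beta-\alpha$ have no color in common.

\begin{lemma}\label{lem:split}
Polynomials in the $I_b$ vanish on split classes.
\end{lemma}

\begin{proof}
Write each block as $b+(\alpha',0)$, where $\alpha'$ collects the points having a color of $\alpha$. Define a ring homomorphism $\delta$ by $F_{b+(\alpha',0)} \mapsto F_b \otimes Z_{\alpha'}$, with new variables $Z_{\alpha'}$ and $F_0=Z_0=1$. The pairing with a split class factors through $\delta$: a monomial in the $Z_{\alpha'}$ acts by restriction to the origin of the corresponding chart and division by the $\Gamma(\alpha'_c)$. Now $\delta(F)$ is the product of the series $F$ of the remaining colors and the low series $\sum Z_{\alpha'}$. Thus $\delta(I)$ involves no $Z_{\alpha'}$ with $\alpha' \neq 0$. As $\alpha \ne 0$, the assertion follows.
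\end{proof}

\begin{construction}\label{constr:refine}
Let $\beta \in \NN^C$ have at most one pinned point. We define a new system $C'$. Each type $\lambda=(m,j)$ with $0 \ne m \le \beta$ contributes
\begin{itemize}
\item colors $\lambda_0,\lambda_1,\lambda_2$ with integers $0,0,1$, if $dj<g(m)$,
\item colors $\lambda_0,\lambda_1$ with integers $0,0$, if $dj=g(m)$,
\item one color with the integer $g(m)-dj$, if $dj>g(m)$.
\end{itemize}
These colors are pinned if and only if $m$ contains a pinned point. We map multidegrees of $C'$ linearly to those of $C$, sending a point of type $(m,j)$ to $(m,j)$ and $(0,1)$ to $(0,1)$. If $a'$ maps to $a$, then $\chi(a') \ge \chi(a)$ holds, so low multidegrees map to low ones. Let $\theta \colon \PPP \to \PPP'$ send $F_b$ to the sum of the $F'_{b'}$ with $b'$ mapping to $b$. Then $\theta(F) = F'$, and thus~\eqref{eq:refactor} holds with $J = I'$.
\end{construction}

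\begin{proposition}\label{prop:generators}
For each $\beta'$ over $\beta$ there is a linear map $\Theta \colon \HHH_{\beta'} \to \HHH_\beta$, such that the following holds.
\begin{enumerate}
\item For $P$ of multidegree $(\beta,e)$, we have $\bangle{P,\Theta\xi} = \bangle{P',\xi}$, where $P'$ is the component of $\theta(P)$ belonging to $\beta'$.
\item The images of split classes and deep classes span $\HHH_\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Setting $D_c := \sum m_cD_{c'}$, where $(m,j)$ is the type of $c'$, defines a finite morphism $\fD_{\beta'} \to \fD_\beta$. In the pull-back of $\fN_\beta$, consider the subbundle where $x$ vanishes on $\Delta := \sum jD_{c'}$. Up to a change of thickening, this is $\fN_{\beta'}$, with $L' = L(-\Delta)$ and the induced tuple $x'$. The preimage of $Y_\beta$ is defined by the divisor $G'' := G - d\Delta \ge G'$.

Choose an effective combination $G_0$ of the $D_{c'}$ with $G'+G_0 \ge 0$, and look at the surjection of vector bundles
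$$
H^0\bigl(L'^d(G_0)/L'^d(-G'')\bigr) \ \to \ H^0\bigl(L'^d(G_0)/L'^d(-G')\bigr).
$$
The section $f(x')$ of the first one cuts out the preimage of $Y_\beta$, and its image cuts out $Y_{\beta'}$. Over the affine bundle of splittings, $f(x')$ has a component in the kernel, along which we pull back the Thom class of the kernel. We define $\Theta\xi$ by multiplying $\xi$ with this class and pushing forward to $\fN_\beta$.

We prove~(i) for $P = F_{b_1} \cdots F_{b_r}$. The preimage of the chart $\prod A_{\beta_i}$ is the disjoint union of the charts $\prod A_{\beta'_i}$, where $\beta'_i$ lies over $\beta_i$ and $\sum\beta'_i=\beta'$. Fix one of them, let $e_i-e'_i$ be the degree of $\Delta$ on its $i$-th factor and set $b'_i := (\beta'_i,e'_i)$. If some $e'_i$ is negative, then the subbundle misses the fixed points and the chart does not contribute. Otherwise it contributes to $\res_{b_1,\ldots,b_r}(\Theta\xi)$ the term
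$$
\res_{b'_1,\ldots,b'_r}(\xi) \ \prod_i
\frac{\Gamma(\chi(b'_i))}{\Gamma(\chi(b_i))}
\cdot \frac{\Gamma(e_i)^{n+2}}{\Gamma(e'_i)^{n+2}}
\cdot \frac{\prod_{c \text{ free}} \Gamma(\beta_{i,c})}{\prod_{c' \text{ free}} \Gamma(\beta'_{i,c'})} .
$$
The first fraction comes from the kernel, which has the weights $\chi(b_i)+1,\ldots,\chi(b'_i)$. If zero is among them, then its section is $f(y_i)$ and supplies the Thom class removed by $\res$. The second fraction is the normal Euler class of the subbundle. The third one compares the Euler classes of the two charts. It arises because multiplying by the Euler class of a chart is the same as restricting to its origin and pushing forward. The product of the three fractions is $\kappa(b'_i)/\kappa(b_i)$, as required.

We prove~(ii) on each graded piece $E^*(\SSS)[[u]]$ of Lemma~\ref{lem:strata}. Distribute the $k_\lambda$ discs of type $\lambda$ among the colors belonging to $\lambda$. This gives a vector $\beta'$. The image of $\fN_{\beta'}$ lies in the union of the given stratum and later ones. Over the given stratum, our Thom class is that of the remaining transversal equations. So $\Theta\xi$ is represented in $E^*(\SSS)[[u]]$ by restricting $\xi$ to the open stratum of $\fN_{\beta'}$, pulling back along $X \to B\GG_m$ where necessary, and applying the transfer for the chosen distribution.

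Let $\alpha$ be the part of $\beta'$ on the free colors $\lambda_0$. By Lemma~\ref{lem:labels}, the group $E^*(\SSS)$ is spanned by such transfers of products $a \times a_0$. Here $a_0$ lives on the open stratum of $\fD_\alpha$, and $a$ is a class of degree at least $kn/2+k_1$ on the label stack of the open stratum of $\fN_{\beta'-\alpha}$, with $k$, $k_1$ taken for $\beta'-\alpha$. Extend both classes by Lemma~\ref{lem:strata}. The Thom isomorphism raises the degree of $a$ by $k$. Thus the product of the extensions is split if $\alpha \ne 0$, and deep if $\alpha=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The proof has two parts. Proposition~\ref{prop:integral} says that the counts have no poles, and Proposition~\ref{prop:ruling} produces a pole from a ruling. For the induction in the first part we need a sharper statement, which involves the linear form
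$$
\nu(\beta,e) := (d-2)e - \sum \bar g_c\beta_c,
\qquad
\bar g_c :=
\begin{cases}
g_c+1, & c \text{ free and } g_c<0,\\
g_c-1, & c \text{ pinned and } g_c>0,\\
g_c, & \text{otherwise.}
\end{cases}
$$

\begin{proposition}\label{prop:integral}
Let $d \ge 4$. For every system and every block $b=(\beta,e)$ with $ne \le N-2$, the element $I_b$ has values in $R$. If $\nu(b)>0$, then it has values in $uR$.
\end{proposition}

The induction step divides the multidegree by $\ell$. The remainder is stored in a pinned point.

\begin{construction}\label{constr:flat}
Given a system $C$, define a system $C^\flat$ as follows. Its free colors are those of $C$ and one more color $*$ with $g_*=0$. Its pinned colors are the blocks $\tau$ of $C$ having all entries less than $\ell$, with
$$
g_\tau := -\lfloor \chi(\tau)/\ell \rfloor .
$$
Every block of $C$ is uniquely of the form $b = \ell(\alpha,e')+\tau$, where $\alpha$ has only free points and $\tau$ is zero or as above. Set
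$$
b^\flat := (\alpha + e'[*] + [\tau],\, e'),
$$
omitting $[\tau]$ if $\tau=0$. Then $\chi(b^\flat) = \lfloor \chi(b)/\ell \rfloor$ holds. The $b^\flat$ are precisely the blocks $(\beta',e')$ of $C^\flat$ with $\beta'_*=e'$. Define $\psi \colon \PPP^\flat \to \PPP$ by $F^\flat_{b^\flat} \mapsto F_b$, sending the other variables to zero. Then $\psi(F^\flat) = F$ holds, and $\psi$ takes low series to low series. Thus~\eqref{eq:refactor} gives
\begin{equation}\label{eq:flat}
I_b = \sum_{\gamma \text{ low}} J_{b-\gamma}\,(J_-^{-1})_\gamma,
\qquad \text{where } J_a = \psi(I^\flat_{a^\flat}) \text{ for all blocks } a.
\end{equation}
\end{construction}

\begin{lemma}\label{lem:cover}
Let $P \in \PPP^\flat$ be homogeneous, of a multidegree which is a sum of blocks $b_i^\flat$. If $P$ has values in $u^jR$, where $j \ge 0$, then $\psi(P)$ has values in $z^jR_1$.
\end{lemma}

\begin{proof}
Write $\sum b_i^\flat = (\beta',e')$ and $\sum b_i = (\beta,e)$. The latter is the multidegree of $\psi(P)$. Given a family $(S',D'_c,L',x')$ in $\fN_{\beta'}$, let $\pi \colon S \to S'$ be the base change along $s \mapsto s^\ell$. The preimage of the pinned divisor $D'_\tau$ is $\ell O_\tau$, where $O_\tau$ is locally given by $s=0$. Writing $\tau = (\beta(\tau),e(\tau))$, we set
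$$
D_c := \pi^*D'_c + \sum_\tau \beta(\tau)_c\,O_\tau,
\qquad
L := \pi^*L'\Bigl(\sum_\tau e(\tau)O_\tau\Bigr),
\qquad
x := \pi^*x',
$$
where $\pi^*D'_c$ is omitted for pinned $c$. This defines $\Psi \colon \fN_{\beta'} \to \fN_\beta$, which is equivariant if $T$ acts on the source via $t \mapsto t^\ell$. By the choice of the $g_\tau$, the preimage of $Y_\beta$ is $Y_{\beta'}$. For any decomposition $(\beta',e') = \sum a_i^\flat$, the fixed points of the $a_i^\flat$ are mapped to those of the $a_i$.

Let $\HHH'$ be the analogue of $\HHH_{\beta'}$ for the new action. We pair $P$ with $\HHH'$ as before, using the factors $\varphi(\kappa)$, and write $\bangle{P,\cdot}'$. On the image of $\HHH_{\beta'}$ this is $\varphi\bangle{P,\cdot}$. By Lemma~\ref{lem:strata}, this image spans $\HHH'$ over $E^*[[u]]$. Hence $\bangle{P,\cdot}'$ has values in $z^jR_1$.

It remains to correct the factors $\kappa$. Let $\eta$ be the Euler class of $H^0(D'_*,L')$. Consider a monomial of $P$. If $\psi$ annihilates it, then one of its blocks has more points of color $*$ than its last entry. In this case the bundle has a weight zero at the fixed points, and $\eta$ restricts to zero. Otherwise the blocks are $a_i^\flat = (\beta'_i,e'_i)$, and $\eta$ restricts to $\prod \varphi\Gamma(e'_i)$.

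For a difference $Q = Q_1-Q_2$ of effective $\mu_\ell$-invariant divisors on $S$, consider $H^0(\OOO(Q_1)/\OOO)$ and $H^0(\OOO(Q_1)/\OOO(Q))$. Take the Euler classes of the summands on which $\mu_\ell$ acts nontrivially. At a fixed point where $Q$ has the multiplicities $q_i$, both are products of factors $u_m$ with $\ell \nmid m$, and their ratio is
$$
\prod_i \Gamma(q_i)/\varphi\Gamma(\lfloor q_i/\ell \rfloor).
$$
Apply this to the free $D_c$, to $Q := \pi^*D'_* + \sum e(\tau)O_\tau$ and to $dQ-G$. If $a_i = (\beta_i,e_i)$, their multiplicities are $\beta_{i,c}$, $e_i$ and $\chi(a_i)$. So we obtain equivariant classes $\omega_1,\omega_2$ on $\fN_{\beta'}$, independent of the monomial, whose restrictions to the fixed points satisfy
$$
\prod_i \kappa(a_i) = \frac{\eta\,\omega_1}{\omega_2}\prod_i \varphi\kappa(a_i^\flat),
\qquad
\omega_2 \in u^r\,\FF_\ell[[z]]^*, \qquad r := \deg\omega_2 .
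$$
For $M = (\ell-1)\ell^t$, the restrictions of $u^{-rM}\omega_2^M$ are congruent to $1$ modulo $z^{\ell^t}$. Thus every $\xi \in \HHH_\beta$ satisfies
$$
\bangle{\psi(P),\xi} = \lim_{t \to \infty} u^{-rM}\bangle{P,\ \eta\,\omega_1\omega_2^{M-1}\,\Psi^*\xi}'
$$
in the $z$-adic topology. The right hand side lies in $z^jR_1$.
\end{proof}

For a system with all $g_c \le 1$, we set $\mu(\beta,e) := (d-2)e-k$, where $k$ is again the number of points with $g_c=1$. Note that $\mu \le \nu$.

\begin{lemma}\label{lem:numerics}
\begin{enumerate}
\item For every low multidegree $\gamma$ we have $\nu(\gamma) \le 0$.
\item If $b'$ maps to $b$ in Construction~\ref{constr:refine}, then $\nu(b') \ge \nu(b)$.
\item If all $g_c \le 1$, then $\ell\,\nu(b^\flat) \ge \mu(b)$ holds for every block $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion~(i) holds because $\nu \le \chi$ in the absence of pinned points.

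For~(ii), let $c'$ be a color of type $(m,j)$. We have to show
$$
\bar g_{c'} \ \le \ \sum m_c\bar g_c - (d-2)j \ = \ g(m)-dj + 2j + o - \varepsilon,
$$
where $o$ counts the free points of $m$ with $g_c<0$ and $\varepsilon \le 1$ the pinned ones with $g_c>0$. We know $g_{c'} \le g(m)-dj$. For free $c'$, this suffices unless $g_{c'}<0$, and then $j \ge 1$ or $o \ge 1$ holds. For pinned $c'$, it suffices unless $j=o=0$ and $\varepsilon=1$. In that case $g(m) \ge 1$ and $\bar g_{c'}=0$.

For~(iii), write $b = \ell(\alpha,e')+\tau$. As $\nu(\alpha,e') \ge \mu(\alpha,e')$, we only need $-\ell\bar g_\tau \ge \mu(\tau)$ for $\tau \ne 0$. Note that $\mu(\tau) \le \chi(\tau)-2e(\tau)$. If $e(\tau) \ge 1$, then $\ell \le 3$ gives $-\ell\bar g_\tau \ge \chi(\tau)-2 \ge \mu(\tau)$. If $\chi(\tau)<0$, then $g_\tau>0$ and $-\ell\bar g_\tau > \chi(\tau) \ge \mu(\tau)$. In the remaining case, $-\ell\bar g_\tau \ge 0 \ge \mu(\tau)$ holds.
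\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:integral}]
Define the \emph{size} of a block as the triple formed by $e$, $|\beta|$ and the number of pinned points, ordered lexicographically. We use induction on the size, for all systems at once. For low $b$ we have $I_b=0$. For other $b$, the multidegrees $b-\gamma$ in~\eqref{eq:refactor} and~\eqref{eq:flat} are nonzero, hence blocks.

\smallskip\noindent
\emph{Step 1: Reduction to deep classes.} By Proposition~\ref{prop:generators}, it suffices to evaluate the components of $\theta(I_b)$ on split and on deep classes. Let $b'$ be the multidegree of such a component; its size is at most that of $b$. By~\eqref{eq:refactor} and Lemma~\ref{lem:numerics}~(i),~(ii), the component is an integer combination of products
$$
I'_{a_0} \cdots I'_{a_r},
\qquad a_0+\ldots+a_r=b', \qquad \nu(a_0) \ge \nu(b).
$$
These vanish on split classes by Lemma~\ref{lem:split}. For $r \ge 1$, they have the required values by induction and Lemma~\ref{lem:product}. Only $I'_{b'}$ is left. So we may assume that all $g_c \le 1$, and we have to consider $\bangle{I_b,\xi}$ for a deep class $\xi$.

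\smallskip\noindent
\emph{Step 2: The degree.} In~\eqref{eq:degree}, a free point contributes at least $n/2-1$ if $g_c=1$, at least $0$ if $g_c=0$ and $-g_c-1$ if $g_c<0$. A pinned point contributes at least $n/2$ if $g_c=1$ and $-g_c$ otherwise. The remaining term is $-(n+2-d)e \ge -(n-2)e$. Summing up, we obtain
$$
\deg\bangle{I_b,\xi} \ \ge \ \frac{n-2}{2}\,(k-2e) + \nu(b)-\mu(b).
$$

\smallskip\noindent
\emph{Step 3: Conclusion.} If $e=|\beta|=0$, then $b$ is a single pinned point, and we have $\bangle{I_b,\xi} = \Gamma(-g_c)\res_b(\xi)$. This lies in $R$ because $g_c \le 1$. It lies in $uR$ if $\nu(b)>0$, that is, if $g_c<0$.

In all other cases, $a^\flat$ has smaller size than $b$ for every block $a \le b$. By induction and Lemma~\ref{lem:product}, products of the $I^\flat_{a^\flat}$ have values in $R$. So~\eqref{eq:flat} and Lemma~\ref{lem:cover} give $\bangle{I_b,\xi} \in R_1$.

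Assume $\mu(b) \le 0$. Then $k \ge (d-2)e \ge 2e$. By Step~2, the degree of $\bangle{I_b,\xi}$ is at least $\nu(b)-\mu(b) \ge \max(0,\nu(b))$, and both assertions follow.

Assume $\mu(b)>0$. For low $\gamma$ we have $\mu(\gamma) \le \nu(\gamma) \le 0$, hence $\mu(b-\gamma)>0$. Lemma~\ref{lem:numerics}~(iii) gives $\nu((b-\gamma)^\flat)>0$. By induction, $I^\flat_{(b-\gamma)^\flat}$ has values in $uR$. Now~\eqref{eq:flat} and Lemmas~\ref{lem:product} and~\ref{lem:cover} give $\bangle{I_b,\xi} \in zR_1$. By Step~2, its degree is at least $-ne \ge 2-N$. Thus it lies in $uR$.
\end{proof}

\begin{proposition}\label{prop:ruling}
Let $d \ge 4$ and assume that $X$ is ruled. Then there are a system, a block $b=(\beta,e)$ and $\xi \in \HHH_\beta$ such that $\bangle{I_b,\xi} \notin R$ for every choice of $N$.
\end{proposition}

\begin{proof}
Write a birational map $Z \times \PP^1 \dashrightarrow X$, with $Z$ smooth and affine, as a tuple $\phi(w;t_0,t_1)$ of binary forms of degree $e \ge 1$ with coefficients in $\OOO(Z)$. Then
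$$
Z \times \AA^1 \times \GG_m \ \to \ V, \qquad (w,t,\lambda) \mapsto \lambda\,\phi(w;1,t)
$$
is birational. Choose a point $(w^0,t^0,1)$ where it is a local isomorphism, with image $y \ne 0$, and local coordinates $w_1,\ldots,w_{n-1}$ of $Z$ at $w^0$. As rational functions on $V$, we can write
$$
w_j = h_j/h, \qquad t = h_n/h, \qquad \lambda^{-1} = h_{n+1}/h,
$$
with forms $h,h_1,\ldots,h_n$ of some degree $a$, a form $h_{n+1}$ of degree $a-1$, and $h(y) \ne 0$. We may assume $\partial_0f(y) \ne 0$ and, after expanding the fractions, $h = h_0\,\partial_0f$. In particular $a \ge d-1$. The differentials of $f$ and of the $n+1$ fractions form a basis of the cotangent space of $\AA^{n+2}$ at $y$.

Take one free color with integer $2$ and one pinned color with integer $0$. Let $\beta$ consist of $k := ae$ free points, forming a divisor $D$, and one pinned point $O$. Then $b := (\beta,e)$ satisfies $\chi(b) = de-2k<0$. Define a $T$-invariant closed substack $\mathcal Z \subseteq \fN_\beta$, supported in $Y_\beta$, by the following conditions, where $\sigma_O$ is a local equation of $O$:
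$$
f(x)|_{2D} = 0,
\qquad
h(x),\ h_1(x),\ldots,h_{n-1}(x),\ \sigma_Oh_n(x),\ \sigma_O^eh_{n+1}(x) \ \text{ vanish on } D.
$$

Consider a decomposition of $b$ into at least two blocks, having $k_i$ free points and last entries $e_i$. We claim that its fixed point with all $y_i=y$ is not in $\mathcal Z$. Otherwise, the condition on $h$ gives $k_i \le ae_i$, hence $k_i=ae_i$, for all $i$. A block without $O$ then has $e_i>0$, and on its disc $h_{n+1}(x)$ has order $(a-1)e_i<k_i$, a contradiction. As $I_b-F_b$ is a combination of products of at least two variables, every $\xi$ supported on $\mathcal Z$ satisfies
$$
\bangle{I_b,\xi} = \bangle{F_b,\xi}.
$$

Next we study $\mathcal Z$ at the fixed point of $b$ given by $y$. We use the chart where $L$ is trivial and $D$ is given by a monic polynomial $\sigma$. The point is $(\sigma,x) = (s^k,ys^e)$. Write tangent vectors as $(\dot\sigma,s^e\delta)$, where $\delta$ is a truncated Laurent series with a pole of order at most $e$. The condition on $h$ determines $\dot\sigma$, through $h(y)\dot\sigma \equiv s^k\,dh(\delta)$ modulo $s^k$. The other conditions then say:
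\begin{itemize}
\item $d(h_j/h)(\delta)$ has no pole for $j = 1,\ldots,n-1$ and $j=n+1$,
\item $d(h_n/h)(\delta)$ has at most a simple pole,
\item $df(\delta)$ vanishes to order at least $2k-de = -\chi(b)$.
\end{itemize}

We show that all these vectors are tangent to a smooth formal family in $\mathcal Z$. Let $w(s)$, $\tau(s)$, $\lambda(s)$ and $\eta(s)$ be formal deformations of $w^0$, $t^0s$, $1$ and $0$, with sufficiently many of their coefficients as parameters. Set $x^0 := \lambda\,\phi(w;s,\tau)$, and let $\sigma$ be the Weierstrass polynomial of $h(x^0)$. Then $f(x^0)=0$ and
$$
h_j(x^0) = w_jh(x^0) \ \ (j<n),
\qquad
s\,h_n(x^0) = \tau h(x^0),
\qquad
\lambda s^eh_{n+1}(x^0) = h(x^0).
$$
Let $x$ arise from $x^0$ by adding $\eta\,h_0(x^0)h(x^0)$ to the zeroth coordinate. Then $x \equiv x^0$ modulo $\sigma$, and $f(x) \equiv \eta\,h(x^0)^2$ modulo $\eta^2\sigma^2$. So $(\sigma,x)$ lies in $\mathcal Z$. Varying $w$, $\lambda$, $\tau$ and $\eta$ to first order produces all the vectors listed above. Hence $\mathcal Z$ is smooth at our point.

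From the list we read off the normal weights. They are $1,\ldots,k$ for $\dot\sigma$, then $n+2$ copies of $1,\ldots,e$ with a single weight $1$ removed, and finally $0,-1,\ldots,\chi(b)+1$. The weight zero belongs to the equation $f(y)=0$. Let $\xi$ be the class which Remark~\ref{rem:fund} provides for the component of $[\mathcal Z/T]$ through our point. The excess intersection formula gives
$$
\res_b(\xi) = \varepsilon\,\frac{\Gamma(k)\,\Gamma(e)^{n+2}}{u\,\Gamma(\chi(b))}
\qquad \text{with } \varepsilon \in 1+z\FF_\ell[[z]].
$$
Thus $\bangle{I_b,\xi} = \varepsilon u^{-1}$, which does not lie in $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $X$ is ruled. Take $b=(\beta,e)$ as in Proposition~\ref{prop:ruling} and choose $N \ge ne+2$. Then $I_b$ has a value outside $R$, contradicting Proposition~\ref{prop:integral}.
\end{proof}

\section{Applications}

We give two applications of Theorem~\ref{thm:main}. The first one provides explicit counterexamples to the L\"uroth problem, which are defined over $\FF_p$ and are Fano varieties as soon as $n \ge d-1$.

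\begin{corollary}\label{cor:fermat}
Let $d \ge 4$ divide $p^r+1$ for some $r \ge 1$, and let $n \ge 2$ be even. Then the Fermat hypersurface $V(x_0^d+\ldots+x_{n+1}^d) \subseteq \PP^{n+1}_\KK$ is unirational but not ruled.
\end{corollary}

\begin{proof}
Unirationality under these assumptions is due to Shioda and Katsura~\cite{SK}. As $p \nmid d$, the hypersurface is smooth and Theorem~\ref{thm:main} applies.
\end{proof}

The second application concerns complex hypersurfaces. It puts no condition on their singularities and can be checked at a single prime.

\begin{corollary}\label{cor:reduction}
Let $n \ge 1$ and let $f \in \ZZ[x_0,\ldots,x_{n+1}]$ be an absolutely irreducible form. Assume that for some prime $p$ its reduction has a simple factor over $\overline\FF_p$ which defines a smooth hypersurface of degree at least four. Then $V(f) \subseteq \PP^{n+1}_\CC$ is not ruled.
\end{corollary}

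\begin{proof}
Otherwise $V(f)$ is ruled over a number field. Enlarging it, we find a prime above $p$ over whose residue field the factor is defined. Consider the model given by $f$ over the local ring of this prime. It is smooth at the generic point of the component defined by the factor. So the special fibre of its normalization has a component birational to that one. By Matsusaka's theorem~\cite[Thm.~IV.1.6]{Ko2}, all components of the special fibre of a normal proper model with ruled generic fibre are ruled. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMS} M.~Abouzaid, M.~McLean, I.~Smith. Gromov--Witten invariants in complex and Morava-local $K$-theories. arXiv:2307.01883.

\bibitem{AB} M.~F. Atiyah, R.~Bott. The Yang--Mills equations over Riemann surfaces. \emph{Philos. Trans. Roy. Soc. London Ser. A} 308, 1983.

\bibitem{Ba} T.~Bachmann. Rigidity in \'etale motivic stable homotopy theory. \emph{Algebr. Geom. Topol.} 21, 2021.

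\bibitem{BBPZ} C.~B\"ohning, H.-C. Graf von Bothmer, A.~Pirutka, Z.~Zhang. Stable irrationality of quartic hypersurfaces. arXiv:2611.15702.

\bibitem{BMMS} R.~R. Bruner, J.~P. May, J.~E. McClure, M.~Steinberger. \emph{$H_\infty$ ring spectra and their applications}. Lecture Notes in Math. 1176, Springer, 1986.

\bibitem{CP} J.-L. Colliot-Th\'el\`ene, A.~Pirutka. Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49, 2016.

\bibitem{dF} T.~de~Fernex. Birationally rigid hypersurfaces. \emph{Invent. Math.} 192, 2013; erratum, 203, 2016.

\bibitem{De} F.~D\'eglise. Around the Gysin triangle II. \emph{Doc. Math.} 13, 2008.

\bibitem{Fi} E.~Fiammengo. Hypersurfaces that are far from ruled. arXiv:2611.22972.

\bibitem{Gi} A.~Givental. Equivariant Gromov--Witten invariants. \emph{Internat. Math. Res. Notices}, no.~13, 1996.

\bibitem{HKR} M.~J. Hopkins, N.~J. Kuhn, D.~C. Ravenel. Generalized group characters and complex oriented cohomology theories. \emph{J. Amer. Math. Soc.} 13, 2000.

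\bibitem{Ho} J.~Hotchkiss. The rationality problem for hypersurfaces of degree at least five. arXiv:2610.10509.

\bibitem{HLR} J.~Hu, T.-J. Li, Y.~Ruan. Birational cobordism invariance of uniruled symplectic manifolds. \emph{Invent. Math.} 172, 2008.

\bibitem{IT} L.~Illusie, M.~Temkin. Expos\'e X: Gabber's modification theorem (log smooth case). \emph{Ast\'erisque} 363--364, 2014.

\bibitem{IM} V.~A. Iskovskikh, Yu.~I. Manin. Three-dimensional quartics and counterexamples to the L\"uroth problem. \emph{Math. USSR-Sb.} 15, 1971.

\bibitem{KV} M.~Kapranov, E.~Vasserot. Vertex algebras and the formal loop space. \emph{Publ. Math. IH\'ES} 100, 2004.

\bibitem{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y. Yu. Birational invariants from Hodge structures and quantum multiplication. arXiv:2508.05105.

\bibitem{Ko1} J.~Koll\'ar. Nonrational hypersurfaces. \emph{J. Amer. Math. Soc.} 8, 1995.

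\bibitem{Ko2} J.~Koll\'ar. \emph{Rational curves on algebraic varieties}. Springer, 1996.

\bibitem{Ko3} J.~Koll\'ar. Algebraic hypersurfaces. \emph{Bull. Amer. Math. Soc.} 56, 2019.

\bibitem{Le} M.~Levine. Oriented cohomology, Borel--Moore homology, and algebraic cobordism. \emph{Michigan Math. J.} 57, 2008.

\bibitem{Qu1} G.~Quick. Stable \'etale realization and \'etale cobordism. \emph{Adv. Math.} 214, 2007.

\bibitem{Qu2} G.~Quick. Torsion algebraic cycles and \'etale cobordism. \emph{Adv. Math.} 227, 2011.

\bibitem{Ra} D.~C. Ravenel. \emph{Complex cobordism and stable homotopy groups of spheres}. Academic Press, 1986.

\bibitem{Re} M.~Reineke. The Harder--Narasimhan system in quantum groups and cohomology of quiver moduli. \emph{Invent. Math.} 152, 2003.

\bibitem{Sch} S.~Schreieder. Stably irrational hypersurfaces of small slopes. \emph{J. Amer. Math. Soc.} 32, 2019.

\bibitem{SK} T.~Shioda, T.~Katsura. On Fermat varieties. \emph{T\^ohoku Math. J.} 31, 1979.

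\bibitem{To1} B.~Totaro. The Chow ring of a classifying space. \emph{Proc. Sympos. Pure Math.} 67, 1999.

\bibitem{To2} B.~Totaro. Hypersurfaces that are not stably rational. \emph{J. Amer. Math. Soc.} 29, 2016.

\end{thebibliography}

\end{document}
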